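\documentclass[11pt,reqno]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper,margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\p}{\partial}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\GO}{\Omega}
\newcommand{\Gd}{\delta}
\newcommand{\Ge}{\varepsilon}
\newcommand{\Gvf}{\varphi}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\Hd}{\dot H^1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}

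\begin{document}

\title{Negative Neumann-Poincar\'e eigenvalues and the topology of domains in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that a smooth bounded domain in three dimensions can be deformed so as to make all its negative Neumann-Poincar\'e eigenvalues arbitrarily small if and only if it is a handlebody. Every other domain has an eigenvalue below $-c$, where $c>0$ is an absolute constant. Moreover, the number $N$ of eigenvalues below $-c$ controls the topology: a domain with connected boundary is obtained by attaching $0$-handles and $1$-handles to a manifold made of at most $CN$ tetrahedra. In particular, for a ball with a knotted tunnel, $N$ determines the knot up to finitely many possibilities and bounds its hyperbolic volume.
\end{abstract}

\noindent{\footnotesize {\bf AMS subject classifications}. 47A75 (primary), 31B10, 57K30 (secondary)}

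\noindent{\footnotesize {\bf Key words}. Neumann-Poincar\'e operator, negative eigenvalue, handlebody, knot, hyperbolic volume, Dirac operator, Morse function.}

\section{Introduction}

The spectrum of the Neumann-Poincar\'e (NP) operator describes how the energy of a charge on a closed surface is divided between the two sides of the surface \cite{KPS}. Its eigenvalues $\lambda$ give the permittivities $(2\lambda+1)/(2\lambda-1)$ at which the enclosed body has a plasmon resonance. Negative eigenvalues come from charges which keep more than half of their energy inside the body, and they correspond to permittivities between $-1$ and $0$.

A ball has no negative NP eigenvalue, and it is a long-standing problem to understand which features of a three-dimensional domain produce them. They were first found on oblate spheroids \cite{Ahner}. Ji and Kang \cite{JK} showed that concavity forces a negative eigenvalue on a surface or on one of its inversions. Circular tori have infinitely many \cite{AJKKM}. Miyanishi and Rozenblum \cite{MR} proved that there are infinitely many on every smooth surface with a negative principal curvature somewhere, and only finitely many on a surface of positive curvature. Flat domains are studied in \cite{AKLM}, and criteria for convex domains were recently given by Goffeng, Helsing and Sundqvist \cite{GHS}.

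So every surface of positive genus has negative eigenvalues. But the proof of this fact is asymptotic and says nothing about the size of the lowest eigenvalues. They can be small: Choi \cite{Choi} showed that the spectrum of a circular torus converges to $[0,1/2]$ as the cross-section shrinks. One may then ask for which topological types the negative spectrum can be removed in the limit by a deformation, and how much of it must remain for the other types.

The present paper answers the first question completely. The negative spectrum can be made arbitrarily small exactly when the domain is a handlebody, of any genus and knotted in any way. All other domains have an eigenvalue below an absolute constant $-c<0$ (Theorem \ref{main1}). For the second question we prove a lower bound. The number of eigenvalues below $-c$ is at least proportional to the number of tetrahedra needed to build the domain, when $0$-handles and $1$-handles are not counted (Theorem \ref{main2}). No bound on curvature, thickness or Lipschitz character is assumed. To our knowledge, these are the first bounds on the size of negative NP eigenvalues of connected surfaces which depend on the topology alone.

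The main analytic tool is a concavity test based on the Dirac operator, which applies to arbitrarily rough limits of domains. It shows that a domain is almost convex at each location and scale, with exceptions which are controlled by the eigenvalues below $-c$. From this we construct a Morse function whose critical points of index greater than one lie in a region of bounded complexity. The use of a quadratic null Lagrangian in the test follows the translation method in the theory of composites \cite{Milton}. Blow-up limits at a boundary point of a fixed domain are used to study the essential NP spectrum in \cite{Jung}. Our construction of handlebodies is modeled on the surgery of Lawson and Michelsohn for positive mean curvature \cite{LM}, and it uses Ahlfors' idea \cite{Ahlfors} of bounding the NP spectrum by a reflection.

The results are stated in section \ref{sec:main}. Section \ref{sec:energy} shows how to count eigenvalues by local test functions, and section \ref{sec:convex} contains the concavity test. The topological bound is proved in section \ref{sec:morse}, and the handlebodies are constructed in section \ref{sec:handle}.

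\section{The NP operator and main results}\label{sec:main}

Let $\GO\subset\Rbb^3$ be a bounded connected open set with $C^\infty$ boundary; we call it a \emph{smooth domain}. We write $\GO^c=\Rbb^3\setminus\GO$. With $\Gamma(x)=-1/(4\pi|x|)$ and the outward unit normal $\nu$, the single layer potential and the NP operator are
\[
\Scal_{\p\GO}[\Gvf](x)=\int_{\p\GO}\Gamma(x-y)\Gvf(y)\,d\sigma(y),\qquad
\Kcal^*_{\p\GO}[\Gvf](x)=\int_{\p\GO}\nu_x\cdot\nabla_x\Gamma(x-y)\Gvf(y)\,d\sigma(y).
\]
We recall the following facts from \cite{KPS}. The map $\Scal_{\p\GO}:H^{-1/2}(\p\GO)\to H^{1/2}(\p\GO)$ is an isomorphism. The operator $\Kcal^*_{\p\GO}$ is compact and self-adjoint on $H^{-1/2}(\p\GO)$ for the inner product $\la\Gvf,\psi\ra_{\p\GO}=-\la\Gvf,\Scal_{\p\GO}[\psi]\ra$. If $v=\Scal_{\p\GO}[\Gvf]$, then
\begin{equation}\label{rayleigh}
\frac{\la\Kcal^*_{\p\GO}[\Gvf],\Gvf\ra_{\p\GO}}{\la\Gvf,\Gvf\ra_{\p\GO}}
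=\frac{\int_{\GO^c}|\nabla v|^2}{\int_{\Rbb^3}|\nabla v|^2}-\frac12 .
\end{equation}
Let $\lmin(\GO)\in[-1/2,0]$ be the bottom of the spectrum, and let $N_\GO(t)$ be the number of eigenvalues less than $-t$, counted with multiplicity.

Two smooth domains are \emph{isotopic} if a smooth isotopy of $\Rbb^3$ takes one to the other. To attach a $0$-handle to a manifold is to add a disjoint closed ball. To attach a $1$-handle is to glue a solid cylinder to the boundary along its two end discs. We say that $\GO$ is a \emph{handlebody} of genus $g$ if $\overline\GO$ is diffeomorphic to a closed ball with $g$ $1$-handles. A tube around a knot is a handlebody. A ball with a knotted tunnel drilled through it is not, although its boundary is also a torus.

\begin{theorem}\label{main1}
There is an absolute constant $c>0$ such that the following hold for every smooth domain $\GO$.
\begin{itemize}
\item[(i)] If $\GO$ is a handlebody, then for every $\Ge>0$ there is a smooth domain $\GO'$ isotopic to $\GO$ such that $\lmin(\GO')>-\Ge$.
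\item[(ii)] If $\GO$ is not a handlebody, then $\lmin(\GO)<-c$.
\end{itemize}
\end{theorem}

Together with \cite{MR}, this divides domains into three classes according to the supremum of $\lmin$ over the isotopy class. For the ball, the supremum is $0$ and is attained. For handlebodies of positive genus, it is $0$ and is not attained. For all other domains it is at most $-c$.

Part (ii) is deduced from the case $N_\GO(c)=0$ of the next theorem.

\begin{theorem}\label{main2}
There are absolute constants $c,C>0$ with the following property. If $\GO$ is a smooth domain with connected boundary, then $\overline\GO$ is obtained by attaching $0$-handles and $1$-handles to a compact $3$-manifold $M$ which has a triangulation with at most $CN_\GO(c)$ tetrahedra.
\end{theorem}

Here $M$ may be empty or disconnected. By Theorem \ref{main1} (i), the number of $1$-handles cannot be bounded in terms of $N_\GO(c)$. The constants come from a compactness argument, and we do not obtain numerical values for them.

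\begin{cor}\label{knots}
Let $\GO$ be a smooth domain such that $\overline\GO$ is homeomorphic to the exterior of a nontrivial knot $K\subset S^3$, for example a ball with a tunnel of knot type $K$. Then $\overline\GO$ has a triangulation with at most $CN_\GO(c)$ tetrahedra. So for each $n$ only finitely many knots occur among such domains with $N_\GO(c)\le n$. If $K$ is hyperbolic, then
\[
\mathrm{vol}(S^3\setminus K)\le C\,v_3\,N_\GO(c),
\]
where $v_3$ is the volume of the regular ideal tetrahedron.
\end{cor}

In the proofs, $C$ denotes constants which may change from line to line.

\section{Counting eigenvalues by local test functions}\label{sec:energy}

Let $\Hd\subset L^6(\Rbb^3)$ be the completion of $C_c^\infty(\Rbb^3)$ in the norm $\|\nabla u\|_{L^2}$. For an open set $U$, let $H_U$ be the subspace of functions vanishing a.e.\ on $U^c$, and let $P_U$ be the orthogonal projection onto $H_U^\perp$. Thus $P_Uu$ has the least energy among the functions which agree with $u$ a.e.\ on $U^c$. Let $A(U)\in[0,\infty]$ be the best constant in
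\[
\int_U|\nabla P_Uu|^2\le A(U)\int_{U^c}|\nabla u|^2,\qquad u\in\Hd .
\]
For a smooth domain $\GO$ we put
\[
E(u)=\int_{\Rbb^3}|\nabla P_\GO u|^2,\qquad E^c(u)=\int_{\GO^c}|\nabla u|^2 .
\]

\begin{lemma}\label{minmax}
Let $\kappa>2$. If $E(u)>\kappa E^c(u)$ for all $u\ne0$ in an $m$-dimensional subspace of $\Hd$, then $N_\GO(\frac12-\frac1\kappa)\ge m$. Moreover,
\begin{equation}\label{Alambda}
A(\GO)=\frac{1-2\lmin(\GO)}{1+2\lmin(\GO)} .
\end{equation}
\end{lemma}

\begin{proof}
For $u\in\Hd$, let $v$ be the single layer potential with the same trace on $\p\GO$. Then $v=P_\GO u$ in $\GO$, and $E^c(v)\le E^c(u)$ by the Dirichlet principle. So it is enough to use single layer potentials in the definition of $A(\GO)$, and \eqref{Alambda} follows from \eqref{rayleigh}. If $E(u)>\kappa E^c(u)$, then $\int_\GO|\nabla v|^2>(\kappa-1)E^c(v)$. Hence $v\neq0$, and the quotient \eqref{rayleigh} is less than $\frac1\kappa-\frac12$. The min-max principle gives the first assertion.
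\end{proof}

Let $0<\Gd\le1$. We say that a ball $B(y,s)$ with $y\in\GO^c$ is \emph{$\Gd$-negative} if there is a Lipschitz function $u$ vanishing outside $B(y,s)$ such that
\begin{equation}\label{negball}
|\nabla u|\le s^{-3/2},\qquad E(u)-2E^c(u)\ge\Gd .
\end{equation}
This notion is invariant under similarities. Two balls $B(y,s)$ and $B(y',s')$ are called \emph{close} if $1/2\le s/s'\le2$ and $|y-y'|\le\min(s,s')$.

\begin{lemma}\label{count}
If there are $n$ $\Gd$-negative balls, no two of which are close, then $n\le C\Gd^{-2}N_\GO(\Gd/42)$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $B(y_i,s_i)$ be the balls and $u_i$ their test functions. Let $G$ be the matrix with entries $G_{ij}=\int\nabla u_i\cdot\nabla u_j$. If $s_i\le s_j$, then $G_{ij}^2\le C(s_i/s_j)^3$, and $G_{ij}=0$ unless the two balls meet. For each $i$ and each integer $l\ge0$, at most $C$ of the balls with radii in $[2^ls_i,2^{l+1}s_i)$ meet $B(y_i,s_i)$, since their centers are $2^ls_i$-separated. Therefore $\sum_{i,j}G_{ij}^2\le Cn$.

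Put $\kappa=2+\Gd/10$, and let $G'$ be the matrix of the form $E-\kappa E^c$ on $u_1,\dots,u_n$. Since $E^c(u_i)\le4\pi/3$, the trace of $G'$ is at least $\Gd n/2$. Suppose that $G'$ has $m$ positive eigenvalues. Since $G'\le G$, their sum is at most the sum of the $m$ largest eigenvalues of $G$. So $\Gd n/2\le(Cmn)^{1/2}$ by the Cauchy-Schwarz inequality. Finally $m\le N_\GO(\Gd/42)$ by Lemma \ref{minmax}, because $\frac12-\frac1\kappa\ge\Gd/42$.
\end{proof}

Thin parts of $\GO^c$ produce negative balls. The proof is a form of the measure density argument for Sobolev extension domains \cite{HKT}. We fix $c_0=10^{-3}$.

\begin{lemma}\label{thin}
If $z\in\GO^c$ and $|\GO^c\cap B(z,r)|<c_0r^3$, then $B(z,s)$ is $\frac1{100}$-negative for some $s\le r$.
\end{lemma}

\begin{proof}
Since $\p\GO$ is smooth, there is a largest $t\in\{r/2,r/4,\dots\}$ such that $|\GO^c\cap B(z,t)|\ge c_0t^3$. After a dilation we have $t=1$, and then $|\GO^c\cap B(z,2)|<8c_0$. Let $u=\min\{1,(2-|x-z|)_+\}$. Then $E^c(u)\le8c_0$, while the Sobolev inequality $\|v\|_{L^6}\le\|\nabla v\|_{L^2}$ gives $E(u)\ge c_0^{1/3}$. So $2^{-3/2}u$ satisfies \eqref{negball} with $s=2$ and $\Gd=1/100$.
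\end{proof}

We collect all the negative balls in one function. By Lemma \ref{count}, there is a maximal family of $\Gd$-negative balls no two of which are close, and it has a finite number $n$ of members. Every $\Gd$-negative ball is close to one of them. List their distinct centers as $p_1,p_2,\dots$ in the farthest-point order \cite{Gonzalez}. This means that $p_l$ maximizes the distance to $\{p_1,\dots,p_{l-1}\}$. We call this distance $r_l$, so that $\infty=r_1\ge r_2\ge\cdots$. The balls of the family and the balls $B(p_l,r_l)$, $l\ge2$, will be called \emph{marked}. There are at most $2n$ marked balls, and they have the following property.
\begin{itemize}
\item[(M)] If $y\ne y'$ are centers of marked balls and $\ell=|y-y'|$, then there is a marked ball with center in $B(y,2\ell)$ and radius in $[\ell/4,2\ell]$.
\end{itemize}
In fact, let $k$ be the last index with $r_k\ge\ell/4$. Then $|y-p_a|<\ell/4$ and $|y'-p_b|<\ell/4$ for some $a\neq b$ not exceeding $k$. For $l=\max(a,b)$ we have $\ell/4\le r_l\le|p_a-p_b|\le2\ell$.

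A \emph{$\Gd$-weight} of $\GO$ is a function of the form
\begin{equation}\label{weight}
w(x)=\Ge+\sum_{B(y,s)\text{ marked}}\frac{s^3}{(s^2+|x-y|^2)^3},\qquad\Ge>0 .
\end{equation}
Let $d(x)=\dist(x,\GO^c)$. The product $d^3w$ is invariant under similarities if $\Ge$ is rescaled accordingly. The centers lie in $\GO^c$, and the integral of a term of the sum does not depend on $y$ or $s$. Hence
\begin{equation}\label{wbounds}
|\nabla^mw|\le C_md^{-m}w\ \text{ in }\GO,\qquad
\int_\GO w\le\Ge|\GO|+C\Gd^{-2}N_\GO(\Gd/42).
\end{equation}

\section{A concavity test and blow-up limits}\label{sec:convex}

Let $\Dcal$ be the Dirac operator on $\Cbb^2$-valued functions,
\[
\Dcal=\begin{pmatrix}\p_3&\p_1-i\p_2\\ \p_1+i\p_2&-\p_3\end{pmatrix}.
\]
By Plancherel's theorem, $\int_{\Rbb^3}|\Dcal\Psi|^2=\int_{\Rbb^3}|\nabla\Psi|^2$. Let $\Phi\in C_c^\infty(\Rbb^3;\Cbb^2)$ have the real components $\Phi_1,\dots,\Phi_4$, and take $\Psi=P_\GO\Phi$. Since $\Dcal\Psi=\Dcal\Phi$ a.e.\ on $\GO^c$, we obtain
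\begin{equation}\label{dirac}
\int_{\GO^c}W(\Phi)\le\sum_{a=1}^4\big(E(\Phi_a)-2E^c(\Phi_a)\big),\qquad W(\Phi):=|\Dcal\Phi|^2-2|\nabla\Phi|^2 .
\end{equation}
The left-hand side is linear in the characteristic function of $\GO^c$, so it passes to weak limits. The next lemma shows that it still detects concavity.

\begin{lemma}\label{concave}
Let $X\subset\Rbb^3$ be closed. Let $\theta\ge0$ be a bounded measurable function which vanishes a.e.\ outside $X$ and satisfies
\begin{equation}\label{thick}
\int_{B(z,s)}\theta\ge c_0s^3\qquad\text{for all } z\in X,\ s>0 .
\end{equation}
If $\int\theta\,W(\Phi)\le0$ for all $\Phi\in C_c^\infty(\Rbb^3;\Cbb^2)$, then every component of $\Rbb^3\setminus X$ is convex.
\end{lemma}

\begin{proof}
Suppose that a component $D$ is not convex. Since $D$ is polygonally connected, there are points $a,b,b'$ with $[a,b]\cup[a,b']\subset D$ and $[b,b']\not\subset D$. Move a segment parallel to $[b,b']$ across the triangle, starting from $a$, until it first meets $X$. Shorten this segment slightly and take a thin rectangle around it in the plane of the triangle. In suitable coordinates we get a rectangle
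\[
\Pi=\{(x_1,x_2,0):\ |x_1-R|\le h,\ |x_2|\le\ell\}
\]
such that $X$ meets its middle line $x_1=R$, but meets neither its half $x_1>R$ nor its sides $x_2=\pm\ell$. We are free to choose $R$, and we take it so large that $R>h$ and $(R-h)^2+\ell^2<R^2$.

Let $(r,\vartheta,x_3)$ be the cylindrical coordinates, and put $\zeta=r+ix_3$. Then $r<R$ at the points of $X$ on the sides of $\Pi$, while $r\ge R$ at some point of $X\cap\Pi$. Let $\Pi'$ be the box of height $|x_3|\le1$ over $\Pi$, and let $\mu\ge R$ be the maximum of $r-\beta x_3^2$ on $X\cap\Pi'$. If $\beta$ is large, all the maximum points are interior to $\Pi'$. Otherwise, letting $\beta\to\infty$, we would find a point of $X$ on a side of $\Pi$ with $r\ge R$. Fix such a $\beta$ and a maximum point $z$. Put $\zeta_0=\zeta(z)$ and $Z=\{x\in X\cap\Pi':\zeta(x)=\zeta_0\}$. This is a compact subset of the interior of $\Pi'$.

In the $\zeta$-plane, take a small disc in the region $r>\mu+\beta x_3^2$ whose closure touches the bounding parabola only at $\zeta_0$. Its center $\zeta_*$ satisfies
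\begin{equation}\label{touch}
\re(\zeta_*-\zeta_0)>0,\qquad|\zeta_*-\zeta(x)|>|\zeta_*-\zeta_0|\quad\text{for }x\in(X\cap\Pi')\setminus Z .
\end{equation}

For a holomorphic function $f$, let $\Phi=f(\zeta)\,(e^{-i\vartheta/2},\,ie^{i\vartheta/2})^t$. Using $\p_1\pm i\p_2=e^{\pm i\vartheta}(\p_r\pm ir^{-1}\p_\vartheta)$, we find
\[
\Dcal\Phi=\Big(2f'+\frac f{2r}\Big)(ie^{-i\vartheta/2},\,e^{i\vartheta/2})^t,\qquad
|\nabla\Phi|^2=4|f'|^2+\frac{|f|^2}{2r^2}.
\]
The terms $|f'|^2$ cancel in $W(\Phi)$. For $f=\big((\zeta_*-\zeta_0)/(\zeta_*-\zeta)\big)^m$, what remains is
\begin{equation}\label{pointwise}
W(\Phi)=|f|^2\Big(\frac{4m}r\re\frac1{\zeta_*-\zeta}-\frac1{2r^2}\Big).
\end{equation}
Choose a smooth function $\chi$ which equals $1$ on an open neighborhood $O$ of $Z$ and has compact support in the part of the interior of $\Pi'$ where $\re(\zeta_*-\zeta)>0$. For large $m$, \eqref{pointwise} shows that $W(\chi\Phi)\ge0$ on $O$, and that $W(\chi\Phi)\ge m/C$ on $B(z,1/m)$. By \eqref{touch}, there is $\tau<1$ such that $|W(\chi\Phi)|\le Cm^2\tau^m$ on $X\setminus O$. Here $C$ and $\tau$ do not depend on $m$. So \eqref{thick} gives
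\[
\int\theta\,W(\chi\Phi)\ge C^{-1}m^{-2}-Cm^2\tau^m>0
\]
for large $m$, contrary to the hypothesis.
\end{proof}

We can now describe a domain near the points where $d^3w$ is small. By a slab we mean the region between two parallel planes.

\begin{prop}\label{blowup}
Let $\GO_j$ be smooth domains with connected boundaries, whose distance functions satisfy $d_j(0)=1$. Let $w_j$ be a $\Gd_j$-weight of $\GO_j$, and suppose that $\Gd_j\to0$ and $w_j(0)\to0$. Then the following hold along a subsequence.
\begin{itemize}
\item[(i)] There are $b\in[0,1]$ and $y_0$ with $|y_0|\ge1$ such that
\[
w_j(x)/w_j(0)\to1-b+b\,|y_0|^6|x-y_0|^{-6}\quad\text{in }C^2(B(0,1/2)).
\]
\item[(ii)] The functions $d_j$ converge locally uniformly to $\dist(\cdot,X)$ for a closed set $X$. The component $D$ of $\Rbb^3\setminus X$ which contains $0$ is convex and is not a slab.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $d_j\to\dist(\cdot,X)$ locally uniformly, and that the characteristic functions of $\GO_j^c$ converge weakly$^*$ in $L^\infty$ to some $\theta$. Clearly $\theta=0$ a.e.\ outside $X$.

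Since $w_j(0)\to0$, each compact subset of $\Rbb^3\times(0,\infty)$ contains, for large $j$, no pair $(y,s)$ such that $B(y,s)$ is marked. The same is then true for $\Gd_j$-negative balls. By (M), two sequences of centers of marked balls cannot converge to different points along the same subsequence. So, after passing to a subsequence, there is a point $y_0$ with $|y_0|\ge1$ which is the only possible finite accumulation point of such centers.

It follows that every sequence of marked balls $B(y_j,s_j)$ has a subsequence along which either $|y_j|+s_j\to\infty$ or $(y_j,s_j)\to(y_0,0)$. The corresponding term of \eqref{weight}, divided by its value at $0$, tends in $C^2(B(0,1/2))$ to $1$ in the first case and to $|y_0|^6|x-y_0|^{-6}$ in the second. Since $w_j/w_j(0)$ is a convex combination of these normalized terms and the constant $1$, we get (i).

We next check \eqref{thick}. Let $z\in X\setminus\{y_0\}$ and $r>0$, and choose $z_j\in\GO_j^c$ tending to $z$. Suppose that $|\GO_j^c\cap B(z_j,r)|<c_0r^3$ for infinitely many $j$. Lemma \ref{thin} gives $\Gd_j$-negative balls $B(z_j,s_j)$ with $s_j\le r$. Then $s_j\to0$, so $z$ is a limit of centers of marked balls, which is impossible. Thus \eqref{thick} holds for $z\neq y_0$. The sets $\GO_j^c$ are connected and unbounded, so $X$ meets every sphere centered at one of its points. In particular $X$ has no isolated point, and \eqref{thick} holds for all $z\in X$ by continuity.

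Let $u$ be a Lipschitz function with compact support. Its support lies in a ball $B(z_j,s)$ with $z_j\in\GO_j^c$, $|z_j|=1$ and $s$ fixed. This ball is not $\Gd_j$-negative for large $j$. Hence the forms of $\GO_j$ satisfy
\begin{equation}\label{limineq}
\limsup_{j\to\infty}\big(E_j(u)-2E_j^c(u)\big)\le0 .
\end{equation}
By \eqref{dirac} and \eqref{limineq}, Lemma \ref{concave} applies, and $D$ is convex.

Suppose finally that $D$ is a slab. Since \eqref{thick} and \eqref{limineq} are invariant under similarities, we may assume that $D=\{0<x_3<1\}$. Let $u(x)=\psi(x_3)\chi(x/R)$ with $R\ge2$. Here $\psi$ is smooth, $\psi=0$ on $(-\infty,1/3]$, $\psi=1$ on $[2/3,\infty)$, and $\chi\in C_c^\infty$ equals $1$ on $B(0,2)$. For large $j$, the set $\GO_j^c$ does not meet the part of the support of $u$ where $1/3\le x_3\le2/3$. So $E_j^c(u)\le CR$. Now let $q\in\Zbb^2$ with $|q|\le R$. By \eqref{thick}, for large $j$ each of the balls of radius $1/4$ about $(q,0)$ and $(q,1)$ meets $\GO_j^c$ in a set of measure at least $c_0/100$. The function $P_{\GO_j}u$ equals $0$ on the first set and $1$ on the second. By the Poincar\'e inequality, its energy in $B((q,0),2)$ is at least $1/C$. These balls have bounded overlap, so $E_j(u)\ge R^2/C$. This contradicts \eqref{limineq} if $R$ is large.
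\end{proof}

\section{Construction of a Morse function}\label{sec:morse}

For an open set $V\neq\Rbb^3$, define the smooth function
\[
F_V(x)=\int_{V^c}\frac{dy}{|x-y|^6},\qquad x\in V .
\]
If $V$ is a half-space, then $F_V=\frac\pi6\dist(\cdot,V^c)^{-3}$.

\begin{lemma}\label{hessian}
Let $D\neq\Rbb^3$ be a convex open set containing $0$, and let $e$ be a unit vector. Then $\p_e^2F_D(0)\ge0$, with equality only if $D$ is invariant under translations in the direction $e$.
\end{lemma}

\begin{proof}
We have $F_D(x)=\frac13\int_{S^2}\rho(x,\omega)^{-3}d\omega$, where $\rho(x,\omega)\in(0,\infty]$ is the distance from $x$ to $\p D$ in the direction $\omega$. Suppose that $\rho(0,\omega)<\infty$, and let $\{y\cdot\nu=h\}$, $h>0$, be a supporting plane at $\rho(0,\omega)\omega$. Then $\rho(te,\omega)\le\rho(0,\omega)(1-te\cdot\nu/h)$ for small $|t|$. Therefore
\[
\rho(te,\omega)^{-3}+\rho(-te,\omega)^{-3}-2\rho(0,\omega)^{-3}\ge12\,t^2\rho(0,\omega)^{-3}(e\cdot\nu)^2h^{-2}.
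\]
If $\rho(0,\omega)=\infty$, the left-hand side is nonnegative. Integrating, we see that $\p_e^2F_D(0)\ge0$. If equality holds, then $e\cdot\nu=0$ a.e.\ on $\p D$, since the radial projection of $\p D$ is locally bi-Lipschitz. By the divergence theorem, the characteristic function of $D$ then has zero derivative in the direction $e$.
\end{proof}

The set $\Rbb^3\setminus X$ in Proposition \ref{blowup} may have components other than $D$. For this reason we use a localized version of $F_\GO$. Let $\Qcal$ be a Whitney decomposition of $\GO$ into dyadic cubes \cite{Stein}, subdivided so that $d/100\le\diam Q\le d/16$ on each cube $Q$. Let $x_Q$ be the center of $Q$ and let $2Q$ be the concentric double. The doubles have bounded overlap. Choose smooth functions $\psi_Q\ge0$ supported in $2Q$, with $\psi_Q=1$ on $Q$ and $|\nabla^m\psi_Q|\le C_md^{-m}$. For an integer $L\ge2$, let $V_Q$ be the component containing $x_Q$ of
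\[
\{y:\ |y-x_Q|<Ld(x_Q),\ d(y)>d(x_Q)/L\},
\]
and define
\[
F=F_{\GO,L}=\frac{\sum_Q\psi_QF_{V_Q}}{\sum_Q\psi_Q}\quad\text{in }\GO .
\]
When a similarity is applied to $\GO$, the cubes and the functions $\psi_Q$ are carried along. Since $B(x_Q,d(x_Q)/2)\subset V_Q\subset B(x_Q,Ld(x_Q))$, we have
\begin{equation}\label{Fbounds}
F\ge C^{-1}L^{-3}d^{-3},\qquad|\nabla^mF|\le C_md^{-3-m}\quad(m\ge0).
\end{equation}

\begin{lemma}\label{Fconv}
For a sequence $L\to\infty$, let $\GO_L$ be smooth domains with $d_L(0)=1$, and let $D_L\ni0$ be convex open sets such that
\begin{equation}\label{near}
|d_L-\dist(\cdot,D_L^c)|\le L^{-2}\quad\text{on }\overline{D_L}\cap B(0,L^2).
\end{equation}
Then there is a convex open set $D\ni0$ such that, along a subsequence, $d_L\to\dist(\cdot,D^c)$ on $\overline D$ and $F_{\GO_L,L}\to F_D$ in $C^2(B(0,1/4))$.
\end{lemma}

\begin{proof}
By Blaschke's selection theorem, we may assume that $D_L$ converges locally in the Hausdorff sense to a convex open set $D\supset B(0,1)$. The first assertion follows from \eqref{near}. Let $2Q$ meet $B(0,1/4)$. Then $|x_Q|\le1/3$ and $2/3\le d_L(x_Q)\le4/3$. By \eqref{near}, the connected set $V_Q$ does not meet $\p D_L$, so $V_Q\subset D_L$. On the other hand, any compact convex subset of $D$ containing $B(0,1/2)$ lies in $V_Q$ for large $L$. By dominated convergence, $F_{V_Q}\to F_D$ in $C^2(B(0,1/4))$, uniformly over such cubes. The partition of unity has uniformly bounded overlap and derivatives there, so $F_{\GO_L,L}\to F_D$ as well.
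\end{proof}

\begin{prop}\label{index}
There are absolute constants $L\ge2$ and $\Gd,\eta\in(0,1)$ with the following property. Let $\GO$ be a smooth domain with connected boundary, let $w$ be a $\Gd$-weight, and put
\[
g=\log F_{\GO,L}-\log w .
\]
\begin{itemize}
\item[(i)] At each point where $d^3w\le\Gd$, either $d|\nabla g|\ge\eta$ or $d^2\nabla^2g$ has two eigenvalues not less than $\eta$.
\item[(ii)] We have $d\,\nabla d\cdot\nabla g\le-1$ at all points of $\GO$ sufficiently near $\p\GO$.
\end{itemize}
\end{prop}

\begin{proof}
For each $L$ there is $\Gd_L\in(0,1/L)$ such that, whenever $d(0)=1$ and a $\Gd_L$-weight satisfies $w(0)\le\Gd_L$, the estimate \eqref{near} holds for some convex open set containing $0$. Otherwise we would have a sequence contradicting Proposition \ref{blowup} (ii), since $\dist(\cdot,X)=\dist(\cdot,D^c)$ on $\overline D$. We show that (i) and (ii) hold with $\Gd=\Gd_L$ and $\eta=1/L$ for all large $L$.

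Suppose that (i) fails for a sequence $L\to\infty$. We normalize so that it fails at $0$ and $d_L(0)=1$. Both Proposition \ref{blowup} and Lemma \ref{Fconv} apply. They give the same set $D$, because the limit of $d_L$ is positive in the set given by the lemma and vanishes on its boundary. So $D$ is not a slab. Up to additive constants, the functions $g$ converge in $C^2$ near $0$ to
\[
g_\infty(x)=\log F_D(x)+h(|x-y_0|),\qquad h(r)=-\log\big(1-b+b|y_0|^6r^{-6}\big).
\]
By assumption, $\nabla g_\infty(0)=0$ and $\nabla^2g_\infty(0)$ has at most one positive eigenvalue.

If $b>0$, then $h'>0$ and $\nabla F_D(0)$ is parallel to $y_0$. For every unit vector $e$ orthogonal to $y_0$, Lemma \ref{hessian} gives
\[
\p_e^2g_\infty(0)=\frac{\p_e^2F_D(0)}{F_D(0)}+\frac{h'(|y_0|)}{|y_0|}>0,
\]
a contradiction. If $b=0$, then $\nabla F_D(0)=0$ and the nonnegative matrix $\nabla^2F_D(0)$ has rank at most one. By Lemma \ref{hessian}, $D$ is invariant under a plane of translations. It is not a slab, so it is a half-space. But then $F_D$ has no critical point. This proves (i).

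For (ii), note that $d|\nabla\log w|\to0$ at $\p\GO$, since $w$ is smooth and positive on $\Rbb^3$. So it suffices to show that $d\,\nabla d\cdot\nabla\log F\le-2$ near $\p\GO$. Suppose that this fails for a sequence $L\to\infty$. For each such $L$, there is a domain in which it fails at points arbitrarily near the boundary. By smoothness of the boundary, we can choose one of these points and normalize so that it is $0$, $d_L(0)=1$, $\nabla d_L(0)=(0,0,1)$, and \eqref{near} holds with $D_L=\{x_3>-1\}$. Lemma \ref{Fconv} then gives $\p_3\log F(0)\to-3$ along a subsequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $L,\Gd,\eta$ as in Proposition \ref{index}, and put $c=\Gd/42$. All constants in this proof are absolute. By \eqref{wbounds} and \eqref{Fbounds}, $g$ tends to $\infty$ at $\p\GO$, and $|\nabla^mg|\le C_md^{-m}$ for $m\ge1$. Since $F\le Cd^{-3}$, there is a constant $T$ such that $d^3w\le\Gd$ wherever $g\ge T-2$.

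Let $\Qcal_0$ be the set of cubes which meet $\{g\le T+2\}$. On such a cube $w\ge C^{-1}d^{-3}$, so $\int_Qw\ge C^{-1}$. By \eqref{wbounds}, $\#\Qcal_0\le C\Ge|\GO|+CN_\GO(c)$. We choose $\Ge$ in \eqref{weight} so small that the first term is less than $1$. Then
\begin{equation}\label{cubes}
\#\Qcal_0\le CN_\GO(c).
\end{equation}

\emph{Step 1: a transversal level.} We claim that there is a function $\tilde g=g+\sum_{Q\in\Qcal_0}a_Q\psi_Q$, with constants $a_Q$, such that
\begin{gather}
d^m|\nabla^m(\tilde g-g)|\le\eta/2\quad(m=0,1,2),\label{small}\\
|\tilde g-T|+d|\nabla\tilde g|\ge\eta'\quad\text{in }\GO,\label{transv}
\end{gather}
where $\eta'\in(0,1)$ is a constant. We use the coloring argument of \cite{Donaldson}. Consider the functions $f$ on a closed unit cube which satisfy fixed bounds on their derivatives of each positive order. For every $\sigma>0$ there is $\sigma'>0$ such that each of them satisfies $|f+a|+|\nabla f|\ge\sigma'$ on the cube for some constant $|a|\le\sigma$. This is clear when $\sup|f|$ is large. For the remaining functions it follows from the theorems of Sard and Arzel\`a-Ascoli.

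Divide $\Qcal_0$ into a bounded number of classes, so that the cubes in one class have disjoint doubles, and treat the classes in turn. For the $l$-th class, we choose $|a_Q|\le\sigma_l$ so that the current function satisfies \eqref{transv} on each cube of the class, with a constant $\sigma_l'$ in place of $\eta'$. Take $\sigma_1$ small, and take each $\sigma_{l+1}$ sufficiently small in terms of $\sigma_l$ and $\sigma_1',\dots,\sigma_l'$. Then \eqref{small} holds, and the later changes reduce each $\sigma_l'$ by at most one half. Outside the cubes of $\Qcal_0$ we have $\tilde g>T+1$. This proves the claim.

\emph{Step 2: the handles.} Let $M=\{\tilde g\le T\}$. By \eqref{transv}, it is a compact manifold with smooth boundary. Outside $M$ we have $g\ge T-2$. So, by Proposition \ref{index} (i) and \eqref{small}, the Hessian of $\tilde g$ has two positive eigenvalues at each critical point outside $M$. Near $\p\GO$ we have $\tilde g=g$, and by Proposition \ref{index} (ii) this function has positive derivative along the outward normal lines. Hence the critical points outside $M$ form a compact set, and $\{\tilde g\le t\}$ is diffeomorphic to $\overline\GO$ for large $t$. After a $C^2$-small change near that compact set, the critical points outside $M$ are nondegenerate and have index $0$ or $1$. By Morse theory \cite{Milnor}, $\overline\GO$ is obtained from $M$ by attaching $0$-handles and $1$-handles.

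\emph{Step 3: the triangulation.} Divide each cube of $\Qcal_0$ into $k^3$ equal cubes, where $k$ is a power of $2$. Triangulate their union as follows. Subdivide the edges at all the vertices lying on them, cone from the centers of the minimal square faces, and then cone from the centers of the cubes. Touching cubes are dyadic and of comparable size. So each small cube is divided into a bounded number of tetrahedra, and up to similarity these belong to a finite list which does not depend on $k$. The piecewise affine interpolant $\hat g$ of $\tilde g$ therefore satisfies
\[
|\hat g-\tilde g|+d|\nabla\hat g-\nabla\tilde g|\le C/k
\]
on every tetrahedron. Fix $k$ so that $C/k<\eta'/4$.

The set $\{|\tilde g-T|\le\eta'/2\}$ is contained in the triangulated region. By \eqref{transv}, it is the product of $\p M$ and an interval, whose fibers are gradient lines of $\tilde g$. On each fiber $\hat g$ is strictly increasing and takes the value $T$ at exactly one interior point. Outside this set, $\hat g-T$ and $\tilde g-T$ have the same sign. So $M$ is homeomorphic to $\{\hat g\le T\}$. The latter set meets each tetrahedron in a convex polytope with at most six vertices. Barycentric subdivision gives a triangulation with at most $Ck^3\#\Qcal_0$ tetrahedra, and the theorem follows from \eqref{cubes}.
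\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} (ii)]
Suppose that $\lmin(\GO)\ge-c$. Then $A(\GO)<\infty$ by \eqref{Alambda}. If $\p\GO$ were disconnected, then $\GO^c$ would have a bounded component. A function equal to $1$ on this component and to $0$ on the rest of $\GO^c$ would give $A(\GO)=\infty$. So $\p\GO$ is connected, and Theorem \ref{main2} applies with $M=\emptyset$. A connected orientable manifold made of $0$-handles and $1$-handles is a handlebody.
\end{proof}

\begin{proof}[Proof of Corollary \ref{knots}]
We may assume that the $1$-handles in Theorem \ref{main2} are disjoint. Cutting $\overline\GO$ along their cross-sectional discs, we obtain the disjoint union of $M$ and some balls. The exterior of a nontrivial knot is irreducible and has incompressible boundary, so every properly embedded disc cuts off a ball from it. Hence one of the pieces is homeomorphic to $\overline\GO$. This piece is not a ball, so it is a component of $M$. This proves the first assertion.

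Only finitely many manifolds can be made from a given number of tetrahedra, and a knot is determined up to reflection by its exterior \cite{GL}. This gives the second assertion. By the theorem of Gromov and Thurston \cite[Chapter 6]{Thurston}, the volume of a hyperbolic knot complement is $v_3$ times the simplicial volume of the exterior relative to its boundary. The simplicial volume does not exceed the number of tetrahedra in any triangulation.
\end{proof}

\section{Attaching handles}\label{sec:handle}

We attach a handle in two stages. The boundary is first shaped into a sharp circular cone, through cones whose angle changes slowly over many scales. A thin tube is then attached to the tip. The spectral theory of conical points is developed in \cite{HP}; here we need only the following estimates. We write $x=(x',x_3)$.

\begin{lemma}\label{reflect}
We have $A(U)\le(1+2\eta)^2$ for each of the following sets.
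\begin{itemize}
\item[(i)] $U=\{|x'|<R(x_3)\}$, where $R>0$ is smooth and $|R'|\le\eta$.
\item[(ii)] $U=\{x\ne0:\ \text{the angle between $x$ and $(0,0,-1)$ is less than }\alpha(|x|)\}$, where $\alpha$ is smooth with values in $(0,\pi/2]$, is constant near $0$ and near $\infty$, and satisfies $r|\alpha'(r)|\le\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
By density, it suffices to consider $u\in C_c^\infty(\Rbb^3)$. In each case we extend $u|_{U^c}$ to a Lipschitz function $v$ with compact support and estimate its energy in $U$.

(i) Let $v(x',x_3)=u(y',x_3)$ in $U$, where $y'=R(x_3)^2x'/|x'|^2$. This function vanishes near the axis. In each horizontal plane, $dx'=(R/|y'|)^4dy'$ and $|\nabla'v|^2dx'=|\nabla'u|^2dy'$. Also $\p_3v=\p_3u+2(R'/R)\,y'\cdot\nabla'u$. Since $|y'|\ge R$, it follows that $(R/|y'|)^2|\p_3v|\le|\p_3u|+2\eta|\nabla'u|$. Hence
\[
\int_U|\nabla v|^2\le\int_{U^c}\Big(|\nabla'u|^2+\big(|\p_3u|+2\eta|\nabla'u|\big)^2\Big)\le(1+2\eta)^2\int_{U^c}|\nabla u|^2 .
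\]

(ii) Let $r=|x|$, let $\phi$ be the longitude, and let $t=\log\tan(\vartheta/2)$, where $\vartheta$ is the angle from $(0,0,-1)$. In these coordinates,
\[
|\nabla u|^2dx=\big(u_t^2+u_\phi^2+r^2\sech^2(t)\,u_r^2\big)\,dt\,d\phi\,dr .
\]
The set $U$ is given by $t<\tau(r)$, where $\tau\le0$ and $r|\tau'|\sech\tau=r|\alpha'|\le\eta$. Let $v(r,t,\phi)=u(r,t^*,\phi)$ in $U$, where $t^*=2\tau(r)-t$. On each sphere $t\mapsto t^*$ is the inversion in a circle, and it is smooth also at the poles. For $t<\tau\le0$ we have $|t|\ge|t^*|$ and $|t|\ge|\tau|$. Therefore
\[
r\sech(t)\,|v_r|\le r\sech(t^*)\,|u_r|+2\eta|u_t| .
\]
Since $|v_t|=|u_t|$ and $v_\phi=u_\phi$, we conclude as in (i).
\end{proof}

A $(1+\eta)$-bi-Lipschitz homeomorphism $\Psi$ of $\Rbb^3$ changes Dirichlet integrals by a factor of at most $(1+\eta)^5$. So the images of the sets in Lemma \ref{reflect} satisfy
\begin{equation}\label{models}
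A(\Psi(U))\le A_\eta:=(1+\eta)^{10}(1+2\eta)^2 .
\end{equation}
The next lemma allows us to patch such estimates together.

\begin{lemma}\label{glue}
Let $U$ and $U_j$ be bounded Lipschitz domains, and let $Z\subset U^c$ be a compact set of measure zero. Suppose that, outside any given neighborhood of $Z$, $U_j$ coincides with $U$ for large $j$. Let $A(U)\le A_0<\infty$. Suppose that each point of $Z$ has a neighborhood, independent of $j$, in which $U_j$ coincides for large $j$ with some open set $U_j'$ satisfying $A(U_j')\le A_0$. Then $\limsup_jA(U_j)\le A_0$.
\end{lemma}

\begin{proof}
For an open set $V$, put $q_V(u)=\int_V|\nabla u|^2-A_0\int_{V^c}|\nabla u|^2$. Then $A(V)\le A_0$ means that $q_V\le0$ on $H_V^\perp$. It suffices to show that $\limsup q_{U_j}(u_j)\le0$ for any unit vectors $u_j\in H_{U_j}^\perp$.

We may assume that $u_j$ converges weakly to some $u$. Then $v_j=u_j-u$ tends to $0$ in $L^2_{\rm loc}$. Each function in $C_c^\infty(U)$ belongs to $H_{U_j}$ for large $j$, and these functions are dense in $H_U$ because $U$ is Lipschitz. So $u\in H_U^\perp$ and $q_U(u)\le0$.

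Choose smooth functions $\chi_0,\dots,\chi_m$ with $\sum\chi_l^2=1$, such that $\chi_0$ vanishes near $Z$ and each of the others has compact support in one of the given neighborhoods. Let $U_j^l$ be the corresponding model sets, with $U_j^0=U$. The characteristic functions of $U_j$ converge a.e.\ to that of $U$, and the gradients $\nabla\chi_l$ have compact support. Hence
\[
q_{U_j}(u_j)=q_U(u)+q_{U_j}(v_j)+o(1)=q_U(u)+\sum_lq_{U_j^l}(\chi_lv_j)+o(1).
\]
It remains to show that the projection of $\chi_lv_j$ onto $H_{U_j^l}$ tends to $0$. Let $\phi_j$ be unit vectors in $H_{U_j^l}$. The functions $\chi_l\phi_j$ are bounded in $\Hd$ and belong to $H_{U_j}$, and their weak limit points belong to $H_U$. By Rellich's theorem,
\[
\int\nabla(\chi_lv_j)\cdot\nabla\phi_j=\int\nabla v_j\cdot\nabla(\chi_l\phi_j)+o(1)
=-\int\nabla u\cdot\nabla(\chi_l\phi_j)+o(1).
\]
The last integral tends to $0$ because $u\in H_U^\perp$.
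\end{proof}

\begin{prop}\label{surgery}
Let $\GO$ be a smooth domain with $\lmin(\GO)>-1/2$. Let $\gamma\subset\GO^c$ be a smooth embedded arc which meets $\p\GO$ exactly at its two end points, and transversally. For every $\Ge>0$ there is a smooth domain $\GO'$, isotopic to $\GO$ with a $1$-handle attached along $\gamma$, such that $\lmin(\GO')>\lmin(\GO)-\Ge$. It can be chosen to coincide with $\GO$ outside any given neighborhood of $\gamma$.
\end{prop}

\begin{proof}
After a small isotopy, $\gamma$ is straight and normal to $\p\GO$ near its ends. Fix $\eta\in(0,1)$ and put $A_0=\max\{A(\GO),A_\eta\}$. At an end point, choose coordinates in which this point is $0$, $\gamma$ starts along the positive $x_3$-axis, and $\GO$ is locally given by $x_3<f(x')$. Since $f$ and $\nabla f$ vanish at $0$, we can modify $f$ away from $0$ so that $\Psi(x)=(x',x_3+f(x'))$ is $(1+\eta)$-bi-Lipschitz on $\Rbb^3$.

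Let $U$ be a set as in Lemma \ref{reflect} (ii), with $\alpha=\arctan\eta$ near $0$ and $\alpha=\pi/2$ for $r\ge1$. Such a function $\alpha$ exists because $\int_0^1dr/r=\infty$. Near each end point, replace $\GO$ by $\Psi(j^{-1}U)$. We apply \eqref{models} and Lemma \ref{glue}, with $Z$ consisting of the two end points. For large $j$ we obtain a Lipschitz domain $\GO_1\subset\GO$ with $A(\GO_1)\le A_0+\eta$. It is smooth except at the end points of $\gamma$, near which it is the image under $\Psi$ of the cone $|x'|<-\eta x_3$.

Next choose a smooth function $R>0$ with $|R'|\le\eta$, $R(t)=-\eta t$ for $t\le-2/\eta$, and $R(t)=1$ for $t\ge0$. Let $U_j$ be the union of $\GO_1$ and the tube of radius $1/j$ about $\gamma$, replaced near each end point by
\[
\Psi\big(\{|x'|<j^{-1}R(jx_3)\}\big).
\]
The pieces match because $\Psi$ preserves $x'$. So, for large $j$, $U_j$ is a smooth domain of the required isotopy type. Near an interior point of $\gamma$, tubular coordinates map a straight circular cylinder onto $U_j$. Their differential at that point is orthogonal, so on a small ball they agree with a $(1+\eta)$-bi-Lipschitz map of $\Rbb^3$. Thus \eqref{models} and Lemma \ref{glue} apply again, now with $Z=\gamma$, and give $\limsup A(U_j)\le A_0+\eta$. Since $A(\GO)\ge1$, this bound tends to $A(\GO)$ as $\eta\to0$. The assertion follows from \eqref{Alambda}.
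\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} (i)]
A handlebody in $\Rbb^3$ can be shrunk by an isotopy to a small round ball with thin $1$-handles attached along disjoint arcs $\gamma_1,\dots,\gamma_g$. The NP eigenvalues of a ball are $1/(2(2k+1))$, $k\ge0$, so $\lmin=0$ for the ball. If $g\ge1$, we apply Proposition \ref{surgery} to the arcs one after another, with $\Ge/g$ in place of $\Ge$ and with disjoint neighborhoods of the arcs.
\end{proof}

\end{document}
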